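\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cA}{\mathcal A}

\begin{document}
\title[Collapsed regions of Einstein manifolds]{Polynomial growth and nilsoliton structure of collapsed regions in Einstein manifolds with Reifenberg local covering geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

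\begin{abstract}
Let $M$ be a complete $n$-manifold of finite volume with $\Ric=-g$ and Reifenberg local covering geometry, or equivalently bounded curvature. We prove that the points whose unit ball has volume at most $\epsilon$ occupy a fraction at most $C\epsilon|\log\epsilon|^C$ of $M$. The power of $\epsilon$ is optimal, and it implies that $M$ grows polynomially when it is measured by the number of unit balls. We also prove that every cusp is, at almost every depth, somewhere close to a space foliated by Einstein solvmanifolds, and that the number of eigenvalues below any $\lambda<1/4$ is linearly bounded by the volume. Nothing is assumed on the dimension, the diameter, the topology, or the regularity of the collapsed limits. The main tool is a monotonicity formula for the heat flow, which holds across singular orbits and changes of rank of the nilpotent structure.
\end{abstract}
\maketitle

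\setcounter{section}{-1}
\section{Introduction}

For a complete connected Riemannian $n$-manifold $(M,g)$ put $v(x)=\vol B_1(x)$, and call $\{v\le\epsilon\}$ the $\epsilon$-collapsed region. When the sectional curvature is bounded and $\epsilon$ is small, this region carries a nilpotent Killing structure by Cheeger-Fukaya-Gromov \cite{CFG}. A bound on the Ricci curvature is not enough for this \cite{An92}. It becomes enough if $M$ has \emph{$(\delta,r)$-Reifenberg local covering geometry} for a small $\delta=\delta(n)$. This means that for each $x\in M$, a lift $\tilde x$ of $x$ to the universal cover of $B_r(x)$ satisfies
\[
d_{GH}\big(B_t(\tilde x),B^n_t(0)\big)\le\delta t,\qquad 0<t\le r;
\]
see \cite{DWY,HKRX}. Under this condition and a two-sided Ricci bound, Jiang-Kong-Xu \cite{JKX} showed that the structure over a compact regular limit is determined by the metric up to conjugation. Singular limits and noncompact manifolds were recently treated by Wang \cite{Wa}, who constructed singular fibrations and nilpotent collapsing structures under a lower Ricci bound.

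These theorems describe $M$ on balls of bounded size. On a large scale the rank of the structure changes, orbits become singular, and little can be said in general, because any F-structure of positive rank is realized by collapsed metrics \cite{CG}. For Einstein metrics with negative constant one expects much more. The model is a locally symmetric space of noncompact type and finite volume. By reduction theory \cite{Bo}, its collapsed region is assembled from finitely many pieces of solvable groups, and a ball of radius $R$ is covered by a number of unit balls that is polynomial in $R$. Other examples with long collapsed regions are the Dehn fillings of Anderson \cite{An06} and Bamler \cite{Ba}. This suggests the following.

\begin{problem}\label{problem}
Let $M$ be a complete Einstein manifold of finite volume with negative Einstein constant and Reifenberg local covering geometry. How large can its collapsed region be, and what does the Einstein equation impose on the nilpotent structure there?
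\end{problem}

Rong's Bochner theorem \cite{Ro} excludes collapse with bounded curvature, uniformly negative Ricci curvature and bounded diameter. Lott \cite{Lo}, Naber-Tian \cite{NT} and B\"ohm-Lafuente \cite{BL} obtained rigidity results for Einstein metrics and Ricci flows that are invariant under a single sheaf or group of symmetries with compact orbit space. In dimension four, collapsed Einstein manifolds with an $L^2$ curvature bound were studied by Cheeger-Tian \cite{CT}. In Problem \ref{problem} there is in general neither a single sheaf of symmetries nor a compact orbit space.

In this paper we address Problem \ref{problem} in every dimension. Recall that $g$ is \emph{$A$-regular}, $A=(A_k)$, if $|\nabla^k\Rm|\le A_k$ for all $k\ge0$. A metric with $\Ric=-g$ and $(\delta(n),r)$-Reifenberg local covering geometry is $A$-regular with $A=A(n,r)$ \cite{An90,CC}, and conversely bounded curvature implies the Reifenberg condition \cite{CFG}. We work with $A$-regular metrics such that
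\begin{equation}\label{ricci}
-\Lambda g\le\Ric\le-g .
\end{equation}
The Einstein case is $\Lambda=1$.

\begin{theorem}\label{thm-volume}
There is $C=C(n,A,\Lambda)$ with the following property. If $(M,g)$ is a complete $A$-regular $n$-manifold of finite volume satisfying \eqref{ricci}, then
\[
\vol\{v\le\epsilon\}\le C\,\epsilon^{1/\Lambda}\,|\log\epsilon|^C\,\vol M,\qquad 0<\epsilon\le1/3 .
\]
\end{theorem}

For a product of $k$ noncompact hyperbolic surfaces of finite area, the left side is comparable to $\epsilon|\log\epsilon|^{k-1}$. So for Einstein metrics the power of $\epsilon$ is optimal, and a logarithmic factor is necessary. For locally symmetric spaces, bounds on the thin part by a small power of $\epsilon$ are known as effective Kazhdan-Margulis theorems \cite{GLM}. The exponent $1$ is critical for the following reason. The number of unit balls needed to cover a region is governed by $\int v^{-1}$, and any smaller exponent would allow this number to grow exponentially.

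\begin{theorem}\label{thm-growth}
Let $(M,g)$ be as in Theorem \ref{thm-volume} with $\Ric=-g$. Then there is $p\in M$ such that for all $R>0$, with $C=C(n,A)$,
\begin{enumerate}
\item[(0.3.1)] $B_R(p)$ is covered by at most $C(1+R)^C\vol M$ unit balls;
\item[(0.3.2)] over any field, the rank of $H_*(B_R(p))\to H_*(M)$ is at most $C(1+R)^C\vol M$.
\end{enumerate}
In particular, if $M$ is closed, then $\sum_ib_i(M)\le C(1+\diam M)^C\vol M$.
\end{theorem}

We turn to the second half of Problem \ref{problem}. A \emph{cusp model} is a possibly incomplete manifold with $\Ric=-g$ that carries a nonzero nilpotent Lie algebra $\mathfrak n$ of Killing fields, acting locally freely, and an $\mathfrak n$-invariant function $f$, such that
\begin{enumerate}
\item[(a)] the distribution orthogonal to the orbits is integrable;
\item[(b)] the orbits are nilsolitons: if $\Ric^{\mathfrak n}$ is the Ricci operator of an orbit, then $E=I+\Ric^{\mathfrak n}$ is a positive definite derivation of $\mathfrak n$;
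\item[(c)] $\nabla^2f=-E$, where $E$ is extended by zero to the normal spaces.
\end{enumerate}
Along a gradient line of $f$ the orbit metric $G$ solves $G'=-2G(E\cdot,\cdot)$. Hence it evolves by automorphisms, and $E$ is constant along the line. Bochner's formula then gives $|\nabla f|^2=|E|^2=\tr E=:a^2$. So the gradient lines through an orbit sweep out a leaf with metric $dt^2+G(e^{-tE/a}\cdot,e^{-tE/a}\cdot)$. This is the Einstein solvmanifold attached to the nilsoliton \cite{He,La01}; it is a real hyperbolic space if $\mathfrak n$ is abelian.

We call $y\in M$ a \emph{$\delta$-cusp point} if $\exp_y^*g$, on the ball of radius $r_*$, is $\delta$-close in $C^{\lceil1/\delta\rceil}$ to a cusp model. The radius $r_*=r_*(n,A)>0$ is fixed in Lemma \ref{lem-rigid}.

\begin{theorem}\label{thm-cusp}
Let $(M,g)$ be as in Theorem \ref{thm-growth}, let $\delta>0$, and let $v(x)=e^{-S}$ with $S\ge3$. For all integers $0\le k<S$, with at most
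\[
C(n,A,\delta)\,\log S\,(\log S+\log^+\vol M)
\]
exceptions, the component of $\{v<e^{-k}\}$ through $x$ contains a $\delta$-cusp point $y$ with $v(y)\ge c(n,A)e^{-k}$.

In particular, every end of $M$ contains a divergent sequence along which the local covers converge smoothly to a cusp model.
\end{theorem}

The Killing fields of these models are limits of short deck transformations, so they belong to the nilpotent structure. The last theorem extends a familiar property of hyperbolic surfaces. For pinched negative sectional curvature, compare \cite{BCD}.

\begin{theorem}\label{thm-spectrum}
Let $(M,g)$ be as in Theorem \ref{thm-volume} and let $\lambda<1/(4\Lambda)$. Then the spectrum of $-\Delta$ in $[0,\lambda]$ consists of at most $C(n,A,\Lambda,\lambda)\vol M$ eigenvalues, counted with multiplicity.
\end{theorem}

For Einstein metrics the threshold $1/4$ is optimal, as products with a noncompact hyperbolic surface show. By smoothing, Theorem \ref{thm-volume} applies with a small loss to the metrics considered in \cite{JKX}.

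\begin{corollary}\label{cor}
Let $(M,g)$ be closed, with \eqref{ricci} and $(\delta(n),r)$-Reifenberg local covering geometry. Then $\vol\{v\le\epsilon\}\le C(n,r,\Lambda,a)\,\epsilon^a\vol M$ for all $\epsilon>0$ and $0<a<1/\Lambda$.
\end{corollary}

We do not prove that the manifolds in Theorem \ref{thm-growth} have finite topological type. The degree of the polynomial that we obtain depends on $A$, and we do not claim that the exponent $1/\Lambda$ is optimal for $\Lambda>1$.

The proofs rest on a function $\Psi$, roughly equal to $-\log v$, for which
\[
\Lambda\int\rho\log\rho+\frac12\int\frac{|\nabla\rho|^2}{\rho}-\int\Psi\rho
\]
is almost nonincreasing under the heat flow. Several ideas in the construction come from earlier work. Entropies corrected by the volume of the orbits appear in Lott \cite{Lo}, following Perelman \cite{Pe}. Subharmonicity of the orbit volume under negative Ricci curvature goes back to Bochner; see \cite{Ro,NT}. For nonabelian orbits, B\"ohm-Lafuente \cite{BL} correct the volume by weights from Lauret's stratification \cite{La10}. These weights jump when the Lie algebra degenerates, and we use instead one implicit time step of the Ricci flow of the orbit. Different ranks are combined as in the height functions of Eskin-Margulis-Mozes \cite{EMM}. The reason that no power of $\epsilon$ is lost in this patching is that the errors are absorbed by a variance term in Bochner's formula.

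The paper is arranged as follows. In Section \ref{sec-heat} we state the main technical result, Theorem \ref{thm-key}, and deduce Theorems \ref{thm-volume} and \ref{thm-growth} and Corollary \ref{cor}. Sections \ref{sec-algebra} and \ref{sec-loops} contain the algebraic and the local geometric preparation. Theorem \ref{thm-key} is proved in Section \ref{sec-potential}, and Theorems \ref{thm-cusp} and \ref{thm-spectrum} in Section \ref{sec-cusps}.

We use the following conventions.

$\bullet$\quad $M$ is always as in Theorem \ref{thm-volume}. Integrals are taken over $M$ unless a domain is shown, and $\Delta=\tr\nabla^2$.

$\bullet$\quad $c,C,C_k$ are positive constants that may change from line to line. They depend only on $n,A,\Lambda$ (and $k$) unless we say otherwise.

$\bullet$\quad A function $F$ is \emph{coarsely Lipschitz} if $|F(x)-F(y)|\le C$ whenever $d(x,y)\le1$. A \emph{smoothing} of $F$ is a smooth $\tilde F$ with $|\tilde F-F|\le C$ and $|\nabla^k\tilde F|\le C_k$ for $k\ge1$. It exists by \eqref{smoothing}.

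$\bullet$\quad A smooth integrable function $\rho>0$ is \emph{$H$-tame} if $f=\log\rho$ satisfies $|\nabla^kf|\le H$ for $1\le k\le4$.

\section{Monotonicity along the heat flow}\label{sec-heat}

In Lemma \ref{lem-depth} we construct a smooth function $\sigma\ge0$ with $|\nabla^k\sigma|\le C_k$ for $k\ge 1$ and
\begin{equation}\label{sigma-v}
c(1+\sigma)^{-C}e^{-\sigma}\le v\le Ce^{-c\sigma}.
\end{equation}
The function $\Psi$ of the introduction is the sum $s+b$ below. The summand $b$ accounts for the singular orbits.

\begin{theorem}\label{thm-key}
Given $H\ge1$ and $0<\eta\le1/2$, there are positive $\kappa,c',C',\tau_0$, depending on $n,A,\Lambda,H,\eta$, as follows. For every $\tau\ge\tau_0$ there are a smooth function $s\ge0$ and a Borel function $b$ on $M$ with
\[
|s-\sigma|\le C\tau,\qquad|\nabla^ks|\le C_k\quad(k\ge1).
\]
If $\rho=e^f$ is $H$-tame, then $\int|b|\rho\le C'\int\rho$, and $\cA(\rho)=-\int\rho\Delta s-\int b\Delta\rho$ satisfies
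\begin{enumerate}
\item[(1.1.1)] $\displaystyle\cA(\rho)\ge(1-\eta)\int(1-e^{-\kappa s})\rho-e^{-c'\tau}\int\rho$;
\item[(1.1.2)] $\displaystyle\int|\nabla^2f|^2\rho\ge\cA(\rho)+\frac{c'}\tau\int\mathfrak e_\rho\,\rho-e^{-c'\tau}\int\rho$,
\end{enumerate}
where $\mathfrak e_\rho\ge0$ is the function defined in \eqref{excess}.
\end{theorem}

Until Section \ref{sec-cusps} only the sign of $\mathfrak e_\rho$ matters. For tame $\rho$, the vector fields that occur in our integrations by parts are integrable together with their divergences. Since $M$ is complete, there are no boundary terms. In particular Bochner's formula gives
\begin{equation}\label{bochner}
\int\big(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\big)\rho=\int\big(\Delta f+\tfrac12|\nabla f|^2\big)\Delta\rho .
\end{equation}

\begin{lemma}\label{lem-heat}
Let $S\ge3$. Let $\rho_0$ be a bounded probability density with $|\nabla^k\log\rho_0|\le C_k$ for all $k\ge1$ and $\int\sigma^2\rho_0\le CS^2$, and let $\rho_t=e^{t\Delta}\rho_0$. Then all $\rho_t$ are $H$-tame for a uniform $H$. For a suitable $\tau=C\log S$ in Theorem \ref{thm-key}, there is $t_1\le S^2$ such that $\int\sigma\rho_{t_1}\le C\log S$ and
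\begin{equation}\label{budget}
\frac c\tau\int_0^{t_1}\!\!\int\mathfrak e_{\rho_t}\rho_t\,dt\le\Lambda\int\rho_0\log\rho_0-\int\sigma\rho_0+\Lambda\log\vol M+C\log S .
\end{equation}
\end{lemma}

\begin{proof}
The heat flow preserves mass and the inequalities $|\Delta^k\rho|\le C_k\rho$. By the elliptic Harnack inequality and interior estimates in exponential charts, $|\nabla^k\log\rho_t|\le C_k$ for all $t$. Also $\rho_t\le e^{Ct}\rho_0$, which justifies differentiating the integrals below. The bounds on $\nabla^ks$ do not depend on $H$, so we can choose $H$ such that both $\rho_t$ and $(1+s)\rho_t$ are $H$-tame. Take $\eta=1/2$, and take $\tau=C\log S\ge\tau_0$ with $e^{-c'\tau}\le S^{-2}$.

Let $\Phi=\frac12(1+s)^2+(1+s)b$. Then $\int\Phi\rho_t\ge-C$ and $\int\Phi\rho_0\le CS^2$. By (1.1.1),
\[
\frac d{dt}\int\Phi\rho_t=\int\Phi\Delta\rho_t\le-\cA\big((1+s)\rho_t\big)+C\le-\frac18\int s\rho_t+C .
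\]
Integrating over $[0,S^2]$, we find $t_1\le S^2$ with $\int s\rho_{t_1}\le C$. Hence $\int\sigma\rho_{t_1}\le C\log S$.

Now put $\mathcal I=\int|\nabla f|^2\rho_t$ and
\[
\mathcal W(t)=\Lambda\int\rho_t\log\rho_t+\tfrac12\mathcal I-\int(s+b)\rho_t .
\]
The derivative of $\frac12\mathcal I$ is the negative of the right side of \eqref{bochner}. So $\Ric\ge-\Lambda g$ and (1.1.2) give
\[
\mathcal W'=-\Lambda\mathcal I-\int\big(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\big)\rho_t+\cA(\rho_t)\le-\frac c\tau\int\mathfrak e_{\rho_t}\rho_t+S^{-2}.
\]
We have $\mathcal W(0)\le\Lambda\int\rho_0\log\rho_0-\int\sigma\rho_0+C\tau$, and $\mathcal W(t_1)\ge-\Lambda\log\vol M-C$ by Jensen's inequality. This proves \eqref{budget}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-volume}]
For $S\ge3$ let
\[
\phi(t)=S-\sqrt{1+(t-S)^2}\le\min\{t,2S-t\},\qquad Z=\int e^{\phi(\sigma)/\Lambda}.
\]
We claim that $Z\le S^C\vol M$. We may assume $Z\ge\vol M$. Then $\rho_0=Z^{-1}e^{\phi(\sigma)/\Lambda}$ satisfies the hypotheses of Lemma \ref{lem-heat}, because $t^2e^{\phi(t)/\Lambda}\le CS^2$ for $t\ge2S$. Moreover
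\[
\Lambda\int\rho_0\log\rho_0-\int\sigma\rho_0\le-\Lambda\log Z .
\]
The right side of \eqref{budget} is nonnegative, and the claim follows. Therefore
\begin{equation}\label{layers}
\vol\{S\le\sigma\le S+1\}\le CS^Ce^{-S/\Lambda}\vol M .
\end{equation}
By \eqref{sigma-v}, $v\le\epsilon$ implies $\sigma\ge|\log\epsilon|-C\log|\log\epsilon|-C$. It remains to sum \eqref{layers} over these values of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-growth}]
By Theorem \ref{thm-volume} there is $p$ with $v(p)\ge c$. Then $\sigma\le C(1+R)$ on $B_{R+1}(p)$. Let $x_1,\dots,x_N$ be a maximal $1$-separated subset of $B_R(p)$. By Bishop-Gromov comparison, \eqref{sigma-v}, and \eqref{layers} with $\Lambda=1$,
\[
N\le C\sum_i\int_{B_{1/2}(x_i)}v^{-1}\le C\int_{\{\sigma\le C(1+R)\}}(1+\sigma)^Ce^\sigma\le C(1+R)^C\vol M .
\]
This is (0.3.1). For (0.3.2) we use the proof of Gromov's Betti number theorem \cite{Gr}. His covering lemma bounds the rank of $H_*(\bigcup_iB_1(x_i))\to H_*(M)$ by a sum over the nonempty intersections of at most $n+1$ concentric balls, enlarged by a factor depending on $n$. His estimate of the content of a ball bounds each term by $C(n,A_0)$. By volume comparison there are at most $CN$ terms.
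\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite{DWY} (see \cite[Theorem 3.2]{JKX}), the Ricci flow $g(t)$ starting at $g$ exists for a definite time, with $|\Ric|\le C$, $|\Rm|\le Ct^{-1/2}$ and $|\nabla^k\Rm|\le C(k,t)$. Here the constants depend on $n,r,\Lambda$. The maximum principle for $\partial_t\Ric=\Delta\Ric+\Rm*\Ric$ gives
\[
-\Lambda-C\sqrt t\le\Ric(g(t))\le-1+C\sqrt t .
\]
Fix $t$ with $(1-C\sqrt t)/(\Lambda+C\sqrt t)>a$, and apply Theorem \ref{thm-volume} to a multiple of $g(t)$. This metric is uniformly bi-Lipschitz to $g$, so volumes and the function $v$ change by bounded factors.
\end{proof}

\section{A concave function of nilpotent metrics}\label{sec-algebra}

In this section the constants depend only on $j\ge1$. Let $\mathcal P$ be the symmetric space of inner products on $\mathbb R^j$. We identify $T_G\mathcal P$ with the $G$-symmetric endomorphisms $E$, normed by $|E|^2=\tr E^2$, so that the geodesics are
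\[
G_t=G(e^{-tE}\cdot,e^{-tE}\cdot).
\]
Let $\mu$ be a nilpotent Lie bracket on $\mathbb R^j$, and write $B\cdot\mu=B\mu(\cdot,\cdot)-\mu(B\cdot,\cdot)-\mu(\cdot,B\cdot)$. In a $G$-orthonormal basis let $|\mu|_G^2=\sum_{a,b,k}(\mu_{ab}^k)^2$. The Ricci operator $\Ric_G$ of the left invariant metric satisfies $\langle\Ric_G,B\rangle=\frac14\langle B\cdot\mu,\mu\rangle$ for every endomorphism $B$ \cite{La10}. If $E$ is diagonal with eigenvalues $e_a$, and $\alpha_{ab}^k=e_k-e_a-e_b$, it follows that
\begin{equation}\label{moment}
|\mu|^2_{G_t}=\sum(\mu_{ab}^k)^2e^{-2t\alpha_{ab}^k},\qquad
\langle\Ric_{G_t},E\rangle=\frac14\sum(\mu_{ab}^k)^2\alpha_{ab}^ke^{-2t\alpha_{ab}^k}.
\end{equation}
So $h(G)=-\frac12\log\det G-\frac18|\mu|_G^2$ is concave on $\mathcal P$, with gradient $I+\Ric_G$. This gradient need not be positive definite. To correct this we define, for $T\ge1$,
\[
\psi(G)=\psi_\mu(G)=\max_{G'\in\mathcal P}\Big(h(G')-\frac{d(G,G')^2}{2T}\Big).
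\]
The expression in parentheses is jointly concave in $(G,G')$, since $\mathcal P$ is a Hadamard manifold, and its Hessian in $G'$ is at most $-1/T$. Hence the maximizer is unique, and $\psi$ is smooth and concave. It is invariant under the inner automorphisms of $\mu$. If we write the maximizer as $G'=G_T$, the first order conditions read
\begin{equation}\label{euler}
\nabla\psi(G)=E=I+\Ric_{G'} .
\end{equation}

\begin{lemma}\label{lem-psi}
There are $e_0,\eta_0\in(0,1)$ and $T_0$ such that, if $T\ge T_0$ and $|\mu|_G\le e^{\eta_0T}$, then $E=\nabla\psi(G)$ satisfies
\begin{enumerate}
\item[(2.1.1)] $e_0I\le E\le CI$ and $|E|\ge1$;
\item[(2.1.2)] $|\psi(G)+\frac12\log\det G|\le CT$ and $-C\le\nabla^2\psi(G)\le0$;
\item[(2.1.3)] $\langle E,I+\Ric_G\rangle\ge|E|^2+\frac cT\min\{1,\,|E-I-\Ric_G|^2+|E\cdot\mu|^2\}$.
\end{enumerate}
If $|\mu|_G\le e^{\eta_0T/2}$ and $\tilde\mu$ is a nilpotent bracket with $|\mu-\tilde\mu|_G\le\iota\le1$, then also
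\begin{enumerate}
\item[(2.1.4)] $|\psi_\mu-\psi_{\tilde\mu}|+|\nabla\psi_\mu-\nabla\psi_{\tilde\mu}|\le e^{CT}\sqrt\iota$ at $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using $e^{2T}G$ as a competitor, we get
\[
-CT\le\psi(G)+\tfrac12\log\det G=T\tr E-\tfrac T2|E|^2-\tfrac18|\mu|_{G'}^2 .
\]
So $|E|\le C$, and the first bound in (2.1.2) holds. By \eqref{euler}, $|\mu|^2_{G'}=-4\tr\Ric_{G'}\le C$. The function $h(G')-d(\cdot,G')^2/2T$ touches $\psi$ from below at $G$, and $d(G,G')\le CT$. Hessian comparison gives the second bound in (2.1.2). Since $\Ric_{G'}$ is nonnegative on central vectors, $E$ has an eigenvalue at least $1$.

For the positivity of $E$ we adapt the argument for Einstein derivations in \cite{He,La10}. Suppose that there is a sequence with $T\to\infty$ and $\eta_0\to0$ along which the least eigenvalue of $E$ has a nonpositive limit. Let $\mu'$ be the array of structure constants in a $G'$-orthonormal eigenbasis of $E$. After passing to a subsequence, $\mu'$ and $E$ converge. The limit $\mu'$ is nilpotent, with Ricci operator $E-I$. Since $|\mu'{}_{ab}^k|e^{T\alpha_{ab}^k}\le e^{\eta_0T}$, in the limit $\mu'{}_{ab}^k\ne0$ implies $e_k\le e_a+e_b$. Let $X$ be a basis vector with eigenvalue $e_a\le0$, and let $B=\ad_X$. As $B\cdot\mu'=0$,
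\[
\tfrac14|B^*\cdot\mu'|^2=\langle E-I,[B,B^*]\rangle=\sum_{b,k}(e_k-e_b)(\mu'{}_{ab}^k)^2\le e_a|B|^2\le0 .
\]
Thus $B^*$ is a derivation. It preserves the lower central series, while $B$ maps each term into the next one. So $\tr B^*B=0$ and $X$ is central. But then $e_a\ge1$, a contradiction.

By \eqref{moment} and \eqref{euler}, with the indices omitted,
\[
\langle E,I+\Ric_G\rangle-|E|^2=\tfrac14\sum\mu^2\alpha(1-e^{-2T\alpha}).
\]
This is at least $c\sum\mu^2\alpha^2=c|E\cdot\mu|^2$, because $|\alpha|\le C$. Since $\mu'=\mu e^{-T\alpha}$ and $(1-e^{-x})^2\le x(1-e^{-2x})$ for real $x$, it is also at least $|\mu-\mu'|^2/4T$. When $|\mu-\mu'|\le1$ we have $|E-I-\Ric_G|\le C|\mu-\mu'|$. This proves (2.1.3).

Finally, for points of the unit ball around $G$, the maximizers for both brackets lie within distance $CT$ of $G$. So $|\psi_\mu-\psi_{\tilde\mu}|\le e^{CT}\iota$ on this ball. Interpolation with the Hessian bound gives (2.1.4).
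\end{proof}

\section{Short loops and almost Killing fields}\label{sec-loops}

We need the nilpotent structure with errors that are bounded by a power of the length of the loops that generate it. We therefore work directly with Gromov's pseudogroup of short loops; see \cite{BK} for background.

\subsection{Charts}
Fix a small $r_0=r_0(n,A)$. For $x\in M$ let $\pi=\exp_x$, and equip $B_{100r_0}(0)\subset T_xM$ with $\pi^*g$. This metric has uniform $C^k$ bounds. We call $B=B_{r_0}(0)$ the \emph{chart at $x$}.

Each preimage of $x$ in $B_{10r_0}(0)$ equals $\gamma(0)$ for a unique isometric embedding $\gamma$ of $B_{20r_0}(0)$ with $\pi\gamma=\pi$. These maps form a finite pseudogroup $\Gamma_x$. Regard $X_\gamma=\gamma-\mathrm{id}$ as a vector field. Let $J\gamma\in\mathbb R^{n+n^2}$ be its $1$-jet at $0$, and put $|\gamma|=|J\gamma|$. A local isometry depends smoothly on its $1$-jet, so $\|X_\gamma\|_{C^k}\le C_k|\gamma|$. The \emph{length} of a word $\omega=\gamma_1^{\pm1}\cdots\gamma_q^{\pm1}$ is $l=\sum|\gamma_i|$. For small elements and small $l$, Taylor's formula gives, in every $C^k$,
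\begin{gather}
X_\omega=\sum\pm X_{\gamma_i}+O(l^2),\qquad\mathcal L_{X_\gamma}g=O(|\gamma|^2),\label{word}\\
X_{\gamma\gamma'\gamma^{-1}\gamma'^{-1}}=-[X_\gamma,X_{\gamma'}]+O\big(|\gamma||\gamma'|(|\gamma|+|\gamma'|)\big).\label{commutator}
\end{gather}
If points of two charts have the same image in $M$, they are related by an isometric transition map. This map identifies the small elements of the two pseudogroups. It changes $|\gamma|$ by a bounded factor and $X_\gamma$ by $O(|\gamma|^2)$.

Let $N_x(t)=\#\{\gamma:|\gamma|\le t\}$. By the pigeonhole principle, $\#\Gamma_x\le C(t)N_x(t)$. A point of $M$ has at most $\#\Gamma_x$ preimages in $B$, and a point of $B_{r_0/4}(x)$ has at least $c\,\#\Gamma_x$ preimages in $B_{r_0/2}(0)$. Hence
\begin{equation}\label{v-count}
c\le v(x)\,\#\Gamma_x\le C .
\end{equation}

Choose a maximal $r_0/4$-separated set $\{x_\alpha\}$, with projections $\pi_\alpha$, and a bump function $\chi\ge0$ on $B$ that equals $1$ on $B_{r_0/2}(0)$. Let $\pi_{\alpha*}$ denote summation over preimages. The function $\nu=\sum_\alpha\pi_{\alpha*}\chi$ is comparable to $1/v$, and $|\nabla^k\nu|\le C_k\nu$. Put $\zeta_\alpha=\chi/(\nu\circ\pi_\alpha)$. Then, for $F\ge0$,
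\begin{equation}\label{partition}
\sum_\alpha\pi_{\alpha*}\zeta_\alpha=1,\qquad|\nabla^k\zeta_\alpha|\le C_kv(x_\alpha),\qquad\sum_\alpha v(x_\alpha)\int_BF\circ\pi_\alpha\le C\int F .
\end{equation}
A coarsely Lipschitz function $F$ has the smoothing
\begin{equation}\label{smoothing}
\tilde F=\sum_\alpha F(x_\alpha)\,\pi_{\alpha*}\zeta_\alpha .
\end{equation}

\subsection{Short bases}
The next lemma is a version of the normal bases of \cite{BK}. We include a proof.

\begin{lemma}\label{lem-basis}
For all sufficiently small $r_1$ and each $x$, there are $\gamma_1,\dots,\gamma_m\in\Gamma_x$, $0\le m\le n+n^2$, as follows. Put $\ell_a=|\gamma_a|$ for $a\le m$ and $\ell_a=r_1$ for $a>m$. Then, with constants independent of $r_1$,
\begin{enumerate}
\item[(3.1.1)] $0<\ell_a\le C\ell_{a+1}$, and $|\sum_{a\le m}t_aJ\gamma_a|\ge c\sum_{a\le m}|t_a|\ell_a$ for all real $t_a$;
\item[(3.1.2)] if $0\le j\le m$ and $|\gamma|<c\ell_{j+1}$, then $\gamma$ is a word in $\gamma_1,\dots,\gamma_j$ of length at most $C|\gamma|$.
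\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\gamma_1,\dots,\gamma_j$ have been chosen. Call a word in them a $j$-word, and let $h_j(\gamma)$ be the distance from $J\gamma$ to the span of their jets. We maintain the following property, with some constant $\theta_j>0$:
\begin{quote}
$(R_j)$ If $|\gamma|\le\sqrt{r_1}$ and $h_j(\gamma)\le\theta_j|\gamma|$, then $\gamma=\omega\gamma'$, where $\omega$ is a $j$-word of length at most $C|\gamma|$ and $|\gamma'|\le|\gamma|/2$.
\end{quote}
It holds for $j=0$ with $\theta_0=1/2$. Let $t=t_{j+1}$ be the minimum of $r_1$ and the norms of all $\gamma$ with $h_j(\gamma)>\theta_j|\gamma|$. Iterating $(R_j)$, we see that each $\gamma$ with $|\gamma|<t$ is a $j$-word of length at most $C|\gamma|$. The same fact at the previous step and \eqref{word} give $t_{j+1}\ge t_j$. If $t=r_1$, we stop.

Otherwise let $L$ be a large constant, to be fixed below. We claim that if $|\gamma|\le Lt$ and $h_j(\gamma)\le\theta_jt/2$, then $\gamma$ is a $j$-word of length at most $C|\gamma|$. Indeed, in iterating $(R_j)$ each remainder $\gamma'$ satisfies $h_j(\gamma')\le h_j(\gamma)+O(L^2t^2)\le\theta_jt$. So $(R_j)$ applies to it again, whether $|\gamma'|\ge t$ or $|\gamma'|<t$.

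Let $h$ be the least value of $h_j$ that exceeds $\theta_jt/2$ on $\{|\gamma|\le Lt\}$. Then $h\le t$. Multiply a minimizer by a $j$-word whose exponents are obtained by rounding the coordinates of its jet. This gives $\gamma_{j+1}$ with $h_j(\gamma_{j+1})=h+O(L^2t^2)$ and $|\gamma_{j+1}|\le C_1t$, where $C_1$ does not depend on $L$. In particular $\ell_{j+1}$ and $h_j(\gamma_{j+1})$ are both comparable to $t$. This gives (3.1.1) and (3.1.2) at this step.

It remains to check $(R_{j+1})$. If $|\gamma|\ge C_2t$, with $C_2$ large and independent of $L$, it follows by rounding. If $|\gamma|<t$, it is already known. In the remaining range, multiply $\gamma$ by a bounded power of $\gamma_{j+1}$ so that
\[
h_j\le h/2+\theta_{j+1}C_2t+O(L^2t^2)<h ;
\]
the last inequality holds for small $\theta_{j+1}$. The product has norm at most $Lt$, if $L$ was chosen large in terms of $C_1,C_2,\theta_j$. By the choice of $h$ and the claim, it is a $j$-word of length at most $Ct$.
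\end{proof}

We fix a small $r_1$ and such a basis at every point. Put $D=n+n^2+1$, and
\[
w_a=-\log\ell_a>0,\qquad\sigma_j=w_1+\dots+w_j\qquad(0\le j\le D).
\]
Note that $w_D$ is constant.

\begin{lemma}\label{lem-depth}
Each $w_a$ is coarsely Lipschitz, and the smoothing $\sigma$ of $\sigma_D$ satisfies \eqref{sigma-v}.
\end{lemma}

\begin{proof}
Let $d(x,x')<r_0$, and mark the objects at $x'$ with a prime. If $\ell_j'/\ell_j$ were very small, then by (3.1.2) the elements $\gamma_1',\dots,\gamma_j'$ would be short words in fewer than $j$ of the $\gamma_a$. By \eqref{word}, the fields $X_{\gamma_a'}/\ell_a'$, $a\le j$, would be within $O(\ell_j')$ in $C^1$ of a space of dimension less than $j$. This contradicts (3.1.1) at $x'$. So $w_j$ is coarsely Lipschitz.

The powers $\gamma_1^k$ with $|k|\le c/\ell_1$ are distinct. Hence $v\le C\ell_1\le Ce^{-\sigma/D}$ by \eqref{v-count}.

For the lower bound, note that $|J\gamma-J\gamma'|\le t/2$ implies $|\gamma^{-1}\gamma'|\le t$ for small elements. So $N_x(2t)\le CN_x(t)$. If $t<c\ell_{j+1}$, the jets of norm at most $t$ lie within $Ct^2$ of a $j$-dimensional subspace, by (3.1.2). Therefore
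\[
N_x(t)\le C(t/t')^jN_x(t'),\qquad t^2\le t'\le t .
\]
We can pass from $r_1$ down to $c\ell_1$, where $N_x=1$, in at most $C\log(2+\sigma)$ steps of these two kinds. This gives
\[
N_x(r_1)\le C(1+\sigma)^C\prod_{j\le m}(\ell_{j+1}/\ell_j)^j\le C(1+\sigma)^Ce^\sigma ,
\]
and \eqref{v-count} finishes the proof.
\end{proof}

\subsection{Almost Killing fields}
Fix $1\le j\le m$. On the chart at $x$ put
\[
Y_a=X_{\gamma_a}/\ell_a,\qquad G_{ab}=g(Y_a,Y_b)\qquad(a,b\le j).
\]
The $Y_a$ are bounded in every $C^k$, and their $1$-jets at $0$ are uniformly independent.

\begin{lemma}\label{lem-fields}
There is a constant $\theta>0$ such that the following holds when $\ell=\ell_j\le c$.
\begin{enumerate}
\item[(3.3.1)] There is a nilpotent Lie bracket $\mu$ on $\mathbb R^j$ with $|\mu|\le C$ such that, in every $C^k$,
\[
\mathcal L_{Y_a}g=O(\ell),\qquad[Y_a,Y_b]=\sum_k\mu_{ab}^kY_k+O(\ell^\theta).
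\]
\item[(3.3.2)] If $e^f$ is $H$-tame, then $\|Y_a(f\circ\pi)\|_{C^1}\le C(H)\ell$.
\item[(3.3.3)] $\vol\{y\in B:\det G(y)\le t\}\le Ct^\theta$ for all $t>0$.
\item[(3.3.4)] Suppose that the charts at $x$ and $x'$ overlap, and that $w_j-w_{j+1}\ge C$ at both points. Under any transition map, $Y_a'=\sum_bS_{ab}Y_b+O(\ell)$ in every $C^k$, where $|S|+|S^{-1}|\le C$ and $|\det S|=e^{\sigma_j(x')-\sigma_j(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The commutator of $\gamma_a$ and $\gamma_b$ has norm at most $C\ell_a\ell_b$. By (3.1.2) it is a word of length at most $C\ell_a\ell_b$ in the $\gamma_k$ with $k<\min\{a,b\}$. So \eqref{word} and \eqref{commutator} give the formulas in (3.3.1), with error $O(\ell)$, for a bounded skew array $\mu$ with $\mu_{ab}^k=0$ unless $k<\min\{a,b\}$. Since the jets of the $Y_a$ are independent, this array satisfies the Jacobi identity up to $O(\ell)$. By the \L ojasiewicz inequality it is within $O(\ell^\theta)$ of a Lie bracket of the same triangular form. Such a bracket is nilpotent.

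(3.3.2) follows by expanding $f\circ\pi\circ\gamma_a=f\circ\pi$.

For (3.3.3), consider first linearly independent Killing fields that span a nilpotent algebra. Let $\mathfrak h$ be the isotropy algebra at a point $y$. For $X\in\mathfrak h$, the operator $\ad_X$ is nilpotent, and it is skew for the inner product of $1$-jets at $y$. So it vanishes. Thus the skew maps $\nabla X(y)$, $X\in\mathfrak h$, commute and annihilate the tangent space of the orbit. For generic $\xi$, the map $X\mapsto\nabla_\xi X$ embeds $\mathfrak h$ in the normal space. Along the geodesic in direction $\xi$, the function $\det G$ therefore vanishes to order exactly $2\dim\mathfrak h\le2j$.

By (3.3.1) and compactness, it follows that for $\ell\le c$, at each point of $\bar B$ some directional derivative of $\det G$ of order between $0$ and $2j$ has absolute value at least $c$. This persists on a ball of definite size. If $|F^{(k)}|\ge c$ on an interval, $k\ge1$, then $\{|F|\le t\}$ has measure at most $Ct^{1/k}$. So Fubini's theorem gives (3.3.3).

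In (3.3.4), each $\gamma_a'$ with $a\le j$ is a word in $\gamma_1,\dots,\gamma_j$ of length at most $C\ell_a'$. This gives the formula with $S_{ab}=n_{ab}\ell_b/\ell_a'$ bounded and $n_{ab}\in\mathbb Z$. Exchanging $x$ and $x'$ gives $S'$ and $n'$ with $SS'=I+O(\ell)$. The integer $\det(n_{ab})\det(n'_{ab})=\det(SS')$ must then be $1$. So $\det(n_{ab})=\pm1$.
\end{proof}

\section{Construction of the potential}\label{sec-potential}

In this section we prove Theorem \ref{thm-key}. We first choose large constants $K\ll K'\ll L$, depending on $n,A,\Lambda$, then a small $\kappa\le1$, and finally $\tau_0\ge1/\kappa$. We use $\psi$ with $T=K'\tau$. The letter $o$ stands for any quantity bounded by $e^{-c'\tau}$ when $\tau\ge\tau_0$, where $c'$ may decrease from line to line. Throughout, $\rho=e^f$ is $H$-tame and $\int\rho=1$. We omit $\pi$ when we pull functions back to a chart.

For $1\le j<D$ let
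\[
U_j=\{x:\ w_j\ge L\tau/4,\ \ w_j-w_{j+1}\ge L\tau/4\}.
\]
On $U_j$ we have $j\le m$ and $\ell=\ell_j\le e^{-L\tau/4}$. By the choice of $L$, each error of the form $e^{CT}\ell^{\theta/2}$ below is $o$.

\subsection{The potential in one chart}
Let $x\in U_j$, and let $Y_a,G,\mu$ be as in Lemma \ref{lem-fields}. On $\Omega=\{\det G\ge e^{-K\tau}\}\subset B$ define
\[
u=\psi_\mu(G)+\sigma_j(x),\qquad\bar u=\bar u_j(x)=\psi_\mu(I)+\sigma_j(x).
\]
Since $G\le CI$, we have $|\mu|_G\le Ce^{K\tau}\le e^{\eta_0T/2}$ on $\Omega$. The function $|\mu|^2$ is convex on $\mathcal P$, so Lemma \ref{lem-psi} applies along the whole geodesic from $I$ to $G$. Integrating (2.1.1) along it gives
\begin{equation}\label{u-bounds}
-\tfrac12e_0\log\det G-C\le u-\bar u\le C(1+|\log\det G|),\qquad|\bar u-\sigma_j(x)|\le CT .
\end{equation}

At $y\in\Omega$, call the span of the $Y_a(y)$ vertical and its orthogonal complement horizontal. We regard $E=\nabla\psi(G(y))$ as a symmetric tensor that vanishes on horizontal vectors. Choose constant linear combinations $Z_a$ of the $Y_a$ that form at $y$ an orthonormal eigenbasis of $E$, with eigenvalues $e_a$. Let $(\nabla Z_a)^{hh}$ and $(\nabla Z_a)^{vv}$ be the horizontal and vertical diagonal blocks of $\nabla Z_a$, and put
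\[
\mathfrak d=\min\Big\{1,\ |E-I-\Ric_G|^2+|E\cdot\mu|^2+\sum_a|(\nabla Z_a)^{hh}|^2\Big\}.
\]

\begin{lemma}\label{lem-pointwise}
On $\Omega$ we have
\[
\Delta u\le-|E|^2-\frac c\tau\,\mathfrak d+o,\qquad\langle\nabla u,\nabla f\rangle=-\langle E,\nabla^2f\rangle+o .
\]
\end{lemma}

\begin{proof}
The coefficients of the $Z_a$ are at most $Ce^{K\tau}$, and $\nabla\psi$ and $\nabla^2\psi$ are bounded. So the errors in (3.3.1) and (3.3.2) contribute $o$ to each formula below, and we omit them.

Near $y$ write $(g(Z_a,Z_b))=e^{-2W}$ with $W$ symmetric. Then $W(y)=0$, and $W$ is a normal coordinate on $\mathcal P$. Let $\xi$ run over an orthonormal basis at $y$ that consists of the $Z_c$ and of horizontal vectors. Since $\frac12\Delta|Z|^2=|\nabla Z|^2-\Ric(Z,Z)$ for a Killing field, at $y$ we have
\begin{align*}
-\Delta W_{aa}&=|\nabla Z_a|^2-\Ric(Z_a,Z_a)-\tfrac12\sum_{\xi,b}\big(\xi\,g(Z_a,Z_b)\big)^2,\\
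\Delta u&=\sum_ae_a\Delta W_{aa}+\sum_\xi\nabla^2\psi(\xi W,\xi W).
\end{align*}
Brackets are vertical, so $\xi\,g(Z_a,Z_b)=-2g(\nabla_{Z_b}Z_a,\xi)$ for horizontal $\xi$. These terms cancel the two off-diagonal blocks of $|\nabla Z_a|^2$. We obtain
\begin{equation}\label{laplacian}
-\Delta u=\sum_ae_a\big(|(\nabla Z_a)^{hh}|^2-\Ric(Z_a,Z_a)\big)-\sum_{\xi\text{ horizontal}}\nabla^2\psi(\xi W,\xi W)+\mathcal V,
\end{equation}
where
\[
\mathcal V=\sum_ae_a\Big(|(\nabla Z_a)^{vv}|^2-\tfrac12\sum_{b,c}\big(Z_cg(Z_a,Z_b)\big)^2\Big)-\sum_c\nabla^2\psi(Z_cW,Z_cW).
\]
By the Killing equation and Koszul's formula, $\mathcal V$ depends only on $\mu$ and $G(y)$. So we may evaluate it on the nilpotent group with the left invariant metric $G(y)$, taking the $Z_a$ to be right invariant. There are no horizontal vectors there, and $u$ is constant because $\psi$ is invariant under inner automorphisms. Thus \eqref{laplacian} gives $\mathcal V=\langle E,\Ric_G\rangle$.

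Now $e_a>0$, $\Ric\le-g$ and $\nabla^2\psi\le0$. Hence
\[
-\Delta u\ge\langle E,I+\Ric_G\rangle+e_0\sum_a|(\nabla Z_a)^{hh}|^2,
\]
and the first assertion follows from (2.1.3). For the second, $Z_aZ_af=0$ gives
\[
\langle\nabla u,\nabla f\rangle=-\sum_ae_ag(\nabla_{\nabla f}Z_a,Z_a)=\sum_ae_ag(\nabla_{Z_a}Z_a,\nabla f)=-\langle E,\nabla^2f\rangle.\qedhere
\]
\end{proof}

The function $u$ is large near singular orbits, and we truncate it there. Put $u^\flat=\min\{u,\bar u+\tau\}$ on $\Omega$ and $u^\flat=\bar u+\tau$ on $B\setminus\Omega$. By \eqref{u-bounds} and the choice of $K$, we have $u>\bar u+\tau$ near $\{\det G=e^{-K\tau}\}$. So $u^\flat$ is Lipschitz. Let $\Omega'=\{u^\flat<\bar u+\tau\}$. By Kato's inequality,
\begin{equation}\label{kato}
\Delta u^\flat\le1_{\Omega'}\Delta u\ \text{ as distributions},\qquad\nabla u^\flat=1_{\Omega'}\nabla u\ \text{ a.e.}
\end{equation}

\subsection{The potential of a fixed rank}
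Let $y\in M$ be a point with $B_{r_0}(y)\subset U_j$. Choose in a Borel way one of the charts at the $x_\alpha$ and a preimage of $y$ in it. Let $c_1>0$ be a small constant. Call $y$ \emph{$j$-bad} if $\det G<e^{-c_1\tau}$ at this preimage. At such points put $u_j=\bar u$, $E_j=0$ and $\mathfrak d_j=0$. At the other points let $u_j,E_j,\mathfrak d_j$ be the values of $u,E,\mathfrak d$ at the chosen preimage.

These objects hardly depend on the choices. By (3.3.4), in any other chart centered in $U_j$, and at any other preimage, the data $Y_a,G,\mu$ differ from the chosen ones by the change of basis $S$ and by errors $O(\ell^\theta)$. The change of basis alters $\psi$ by $-\log|\det S|$, and this cancels exactly against the change of $\sigma_j$. Also $\det G$ changes by a bounded factor, up to $O(\ell)$. So in every chart centered in $U_j$, wherever $u_j$ is defined, the following holds by (2.1.4), (3.3.3) and \eqref{u-bounds}:
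\begin{enumerate}
\item[(i)] the preimage of the $j$-bad set has measure $o$, and on it $|u_j-u^\flat|\le C\tau$;
\item[(ii)] its complement lies in $\Omega'$, and there $|u_j-u|+|E_j-E|+|\mathfrak d_j-\mathfrak d|=o$.
\end{enumerate}
In particular
\begin{equation}\label{L1}
\|u_j-u^\flat\|_{L^1}=o,\qquad\|u_j-\bar u\|_{L^1}\le C,
\end{equation}
and by \eqref{partition} the integral of $\rho$ over the $j$-bad set is $o$.

\begin{lemma}\label{lem-weak}
Let $\varphi\ge0$ be smooth with $|\nabla^k\varphi|\le C(H)\rho$ for $0\le k\le2$, and suppose that the $1$-neighborhood of its support lies in $U_j$. Then
\[
\int u_j\Delta\varphi\le-\int\Big(|E_j|^2+\frac c\tau\mathfrak d_j\Big)\varphi+o,\qquad
\int u_j\dv(\varphi\nabla f)=\int\langle E_j,\nabla^2f\rangle\varphi+o .
\]
\end{lemma}

\begin{proof}
By \eqref{partition}, the two left sides equal $\sum_\alpha\int_Bu_j\Delta(\zeta_\alpha\varphi)$ and $\sum_\alpha\int_Bu_j\dv(\zeta_\alpha\varphi\nabla f)$. In each chart replace $u_j$ by $u^\flat$, integrate by parts, and use \eqref{kato}, Lemma \ref{lem-pointwise}, (i) and (ii). The error in the chart at $x_\alpha$ is $o\cdot v(x_\alpha)\rho(x_\alpha)$, and $\sum_\alpha v(x_\alpha)\rho(x_\alpha)\le C(H)$.
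\end{proof}

\subsection{Patching different ranks}
Put $d_a=(D+1-a)L\tau$ and $\beta_j=d_1+\dots+d_j$, and call $\sigma_j-\beta_j$ the \emph{score} of $j$, for $0\le j\le D$. Suppose that at some point the score of $j\ge1$ is within $L\tau/4$ of the largest score. Comparing it with the score of $j-1$ gives $w_j\ge d_j-L\tau/4$, and in particular $j<D$. Comparing it with the score of $j+1$ gives $w_{j+1}\le d_{j+1}+L\tau/4$. Hence
\begin{equation}\label{gap}
w_j\ge L\tau/2,\qquad w_j-w_{j+1}\ge L\tau/2 .
\end{equation}

For $1\le j<D$, let $\chi_j$ be the smoothing \eqref{smoothing} of the indicator function of the set where $\min\{w_j,w_j-w_{j+1}\}\ge3L\tau/8$. It equals $1$ wherever \eqref{gap} holds, and the $1$-neighborhood of its support lies in $U_j$. By (3.3.4) and Lemma \ref{lem-psi}, the values of $\bar u_j$ at the centers of overlapping charts differ by at most $C$. So \eqref{smoothing} gives a smoothing $s_j$ of $\bar u_j-\beta_j$ near the support of $\chi_j$. By \eqref{u-bounds}, $s_j$ differs from the score of $j$ by at most $L\tau/16$. For $j=0$ put $\chi_0=1$, and let $s_0,u_0,E_0,\mathfrak d_0$ be zero. Define
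\[
s=\frac1\kappa\log\sum_{j<D}\chi_je^{\kappa s_j},\qquad p_j=\chi_je^{\kappa(s_j-s)},\qquad b_j=u_j-\beta_j-s_j,\qquad b=\sum_jp_jb_j,
\]
and
\begin{equation}\label{excess}
\mathfrak e_\rho=\sum_{j\ge1}p_j\big(|\nabla^2f+E_j|^2+\mathfrak d_j\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-key}]
We have $s\ge0$, $\sum p_j=1$ and $p_0=e^{-\kappa s}$. By \eqref{gap}, $\chi_j=1$ for an index of largest score. So $|s-\sigma|\le C\tau$. Where $0<\chi_j<1$, we have $s_j\le s-L\tau/8$. Hence all terms that contain a derivative of some $\chi_j$ are $o$, and the derivatives of $s$ and $p_j$ are bounded independently of $\kappa$ and $H$. More precisely, let $P=\sum_{i<j}p_ip_j$. From $\nabla p_j=\kappa p_j\sum_ip_i\nabla(s_j-s_i)+o$ we get
\begin{equation}\label{weights}
\begin{gathered}
|\nabla p_j|+|\nabla^2p_j|\le C\kappa P+o,\\
\nabla s=\sum p_j\nabla s_j+o,\qquad\Big|\Delta s-\sum p_j\Delta s_j\Big|\le C\kappa P+o .
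\end{gathered}
\end{equation}
In particular the values of $P$ on a unit ball are comparable, up to an error $o$. From now on $C$ may depend on $H$, but not on $\kappa$. By \eqref{L1} and \eqref{partition},
\begin{equation}\label{b-bound}
\int_{\operatorname{supp}\chi_j}|b_j|\rho\le C,\qquad\int_{\operatorname{supp}\chi_j}|b_j|P\rho\le C\int P\rho+o .
\end{equation}
The first bound gives $\int|b|\rho\le C$.

Write $\mathcal E=C\kappa\int P\rho+o$ and $\bar E=\sum p_jE_j$. By \eqref{weights}, the function $p_j\Delta\rho$ differs from each of $\Delta(p_j\rho)$ and $\dv(p_j\rho\nabla f)$ by at most $(C\kappa P+o)\rho$. Substitute these two expressions in turn in $\cA(\rho)$, use \eqref{b-bound}, and apply Lemma \ref{lem-weak} with $\varphi=p_j\rho$. After integration by parts, the terms with $s_j$ cancel $\int\rho\Delta s$ up to $\mathcal E$, again by \eqref{weights}. We obtain
\begin{align}
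\cA(\rho)&\ge\int\sum_jp_j\Big(|E_j|^2+\frac c\tau\mathfrak d_j\Big)\rho-\mathcal E,\label{drift}\\
\cA(\rho)&\le-\int\langle\bar E,\nabla^2f\rangle\rho+\mathcal E.\label{kinetic}
\end{align}

Outside the bad sets, $|E_j|\ge1$ for $j\ge1$. Since $P\le1-p_0$, \eqref{drift} gives (1.1.1) as soon as $C\kappa\le\eta$.

Outside the bad sets, $E_j$ also has rank $j$, and its nonzero eigenvalues are at least $e_0$. So $|E_i-E_j|\ge e_0$ for $i\ne j$, and the variance
\[
\mathrm{Var}=\sum_jp_j|E_j|^2-|\bar E|^2=\sum_{i<j}p_ip_j|E_i-E_j|^2
\]
is at least $e_0^2P$. Now expand $|\nabla^2f|^2=|\nabla^2f+\bar E|^2-2\langle\bar E,\nabla^2f\rangle-|\bar E|^2$. Using \eqref{kinetic} and then \eqref{drift}, we find
\[
\int|\nabla^2f|^2\rho\ge\cA(\rho)+\int\Big(|\nabla^2f+\bar E|^2+\mathrm{Var}+\frac c\tau\sum_jp_j\mathfrak d_j\Big)\rho-3\mathcal E .
\]
For small $\kappa$ we have $3\mathcal E\le\frac12\int\mathrm{Var}\,\rho+o$. Since $|\nabla^2f+\bar E|^2+\mathrm{Var}=\sum_jp_j|\nabla^2f+E_j|^2$, this proves (1.1.2).
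\end{proof}

\section{Structure of the cusps and small eigenvalues}\label{sec-cusps}

\subsection{Almost equality in the monotonicity formula}

\begin{lemma}\label{lem-rigid}
Let $\Ric=-g$, and let $H,\eta$ be as in Theorem \ref{thm-key}. For each $\delta>0$ there are $c_\delta,\tau_\delta>0$, depending also on $n,A,H,\eta$, as follows. Suppose that $\tau\ge\tau_\delta$, that $\rho$ is $H$-tame, that $s(y)\ge1/\kappa$, and that $B_1(y)$ contains no $\delta$-cusp point. Then
\[
\int_{B_1(y)}\mathfrak e_\rho\,\rho\ge c_\delta\int_{B_1(y)}\rho .
\]
\end{lemma}

\begin{proof}
Since $p_0(y)\le1/2$, there is $j\ge1$ with $p_j\ge1/(4D)$ on a ball of definite radius around $y$. By (3.3.3), the preimage of this ball in the chart at $y$ contains a ball $B'$ of definite radius on which $\det G\ge c$. This radius depends only on $n$ and $A$; we call it $2r_*$. For large $\tau$ no point of $B'$ lies over the $j$-bad set.

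Suppose that the lemma fails along a sequence with $\tau\to\infty$ in which the ratio of the two integrals tends to zero. We may assume that $j$ is constant. By \eqref{v-count} and (ii) in Section \ref{sec-potential},
\[
\int_{B'}\big(|\nabla^2f+E|^2+\mathfrak d\big)\to0 .
\]
After passing to a subsequence and subtracting constants from $f$, the metrics, the fields $Y_a$ and the brackets $\mu$ converge smoothly, and $f$ converges in $C^3$. By Lemma \ref{lem-fields}, the limit fields are pointwise independent Killing fields. They span a nilpotent algebra and annihilate $f$. Since $\mathfrak d\to0$ in measure, $E$ converges in measure to $I+\Ric_G$. This tensor is therefore a derivation, it is at least $e_0I$, and it equals $-\nabla^2f$. Also $(\nabla Z_a)^{hh}=0$ in the limit, which says that the horizontal distribution is integrable.

So the limit is a cusp model, and the center of $B'$ eventually projects to a $\delta$-cusp point. This is a contradiction.
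\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cusp}]
We may assume that $S$ is large in terms of $\delta$. Let $\tilde d$ be a smoothing of $d(x,\cdot)$, and let $\rho_0$ be the probability density proportional to $e^{-C_0\tilde d}$, with $C_0$ large. By volume comparison, $\rho_0\le C/v(x)$, and the mass of $\rho_0$ outside $B_R(x)$ is at most $Ce^{-R}$. By \eqref{sigma-v}, $S-C\log S\le\sigma(x)\le CS$. So Lemma \ref{lem-heat} applies and gives
\begin{equation}\label{total}
\int_0^{t_1}\!\!\int\mathfrak e_{\rho_t}\rho_t\,dt\le C\log S\,(\log S+\log^+\vol M).
\end{equation}

Let $z$ be a smoothing of $-\log v$, and let $\phi$ be a smooth nondecreasing function that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Let $O_k$ be the component of $\{v<e^{-k}\}$ through $x$. Put $\phi_k=\phi(z-k-C_1)$ on $O_k$ and $\phi_k=0$ elsewhere. For large $C_1$ this function is smooth. The $1$-neighborhood $F_k'$ of $F_k=\operatorname{supp}\nabla\phi_k$ then lies in $O_k\cap\{v\ge ce^{-k}\}$. In particular the sets $F_k'$ have bounded overlap.

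Let $C_2\log S\le k\le S-C_2$, with $C_2$ large. On the support of $\phi_k$ we have $\sigma\ge k/2$ by \eqref{sigma-v}, and hence $s\ge1/\kappa$. Moreover $\int\phi_k\rho_0\ge3/4$, while $\int\phi_k\rho_{t_1}\le1/4$ by Lemma \ref{lem-heat}. As $|\frac d{dt}\int\phi_k\rho_t|\le C\int_{F_k}\rho_t$, it follows that
\[
\int_0^{t_1}\!\!\int_{F_k}\rho_t\,dt\ge c .
\]
If $F_k'$ contains no $\delta$-cusp point, cover $F_k$ by unit balls centered in $F_k$ with bounded overlap. Lemma \ref{lem-rigid} shows that $F_k'$ contributes at least $c\,c_\delta$ to the left side of \eqref{total}. This bounds the number of such $k$.

For the last assertion, note that $v\to0$ at infinity because the volume is finite. So for large $k$, a component of $\{v<e^{-k}\}$ that meets a given component of the complement of a compact set lies in it. Now let $x$ diverge in the given end, and let $\delta\to0$ slowly.
\end{proof}

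\subsection{Small eigenvalues}

\begin{proof}[Proof of Theorem \ref{thm-spectrum}]
Put $\lambda_0=1/(4\Lambda)$, and choose $0<\eta\le1/2$ with $\lambda\le\lambda_0-3\eta$. Let $\phi$ be as in the preceding proof, let $\tilde d$ be a smoothing of the distance to a point, and for $S,R\ge1$ put
\[
q=\lambda_0\big(1-\phi(\sigma/S-1)\big),\qquad q_R=q+\phi(\tilde d/R-1).
\]
We claim that $-\Delta+q_R\ge\lambda_0-2\eta$ if $S$ and $R$ are large in terms of $n,A,\Lambda,\eta$.

Let $\lambda_1$ be the bottom of the spectrum of this operator. We may assume that $\lambda_1<\lambda_0$. Since $q_R\ge1$ outside a compact set, $\lambda_1$ has a positive eigenfunction $\varphi$ with $\int\varphi^2=1$. By the Harnack inequality and interior estimates, $\rho=\varphi^2$ is $H$-tame, with $H$ independent of $S$ and $R$. Apply Theorem \ref{thm-key} with a fixed $\tau$ such that $e^{-c'\tau}\le\eta$. Then take $S$ and $R$ so large that $e^{-\kappa s}\le\eta$ on $\{\sigma\ge S\}$ and $|\Delta q_R|\le\eta$. By (1.1.1) and (1.1.2),
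\[
\int|\nabla^2f|^2\rho\ge\int_{\{\sigma\ge S\}}\rho-4\eta .
\]
On the other hand $\Delta f+\frac12|\nabla f|^2=2(q_R-\lambda_1)$. So the right side of \eqref{bochner} equals $2\int\rho\Delta q_R\le2\eta$, and
\[
\int|\nabla^2f|^2\rho\le4\Lambda\int|\nabla\varphi|^2+2\eta .
\]
Since $q_R\ge\lambda_0$ on $\{\sigma\le S\}$, we conclude that
\[
\lambda_1=\int|\nabla\varphi|^2+\int q_R\rho\ge\lambda_0(1-6\eta)\ge\lambda_0-2\eta .
\]
This proves the claim. Letting $R\to\infty$ gives $-\Delta+q\ge\lambda_0-2\eta$.

Consequently every $\varphi$ in the spectral subspace of $-\Delta$ for $[0,\lambda]$ satisfies
\begin{equation}\label{mass}
\eta\int\varphi^2\le\int q\varphi^2\le\int_{\{\sigma\le2S\}}\varphi^2 .
\end{equation}
By \eqref{sigma-v} and the curvature bound, the injectivity radius is at least $c(S)$ on $\{\sigma\le2S\}$. For small $r$, cover this set by at most $Cr^{-n}\vol M$ balls of radius $r$ with bounded overlap. If $\varphi$ has mean zero on each of them, the Poincar\'e inequality bounds the right side of \eqref{mass} by $Cr^2\int|\nabla\varphi|^2\le Cr^2\int\varphi^2$. When $Cr^2<\eta$, this forces $\varphi=0$. So the spectral subspace has dimension at most $Cr^{-n}\vol M$.
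\end{proof}

\end{document}
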